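\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{times}
\usepackage{a4wide}

\def \RR {\mathbb R}
\def \ZZ {\mathbb Z}
\def \eps {\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Nets, volume and spectrum without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that the distances in a closed Riemannian manifold $M$ agree, up to an error $\eps$, with those of a fixed closed Riemannian manifold $N$ of the same dimension. How much of the geometry of $N$ does $M$ inherit?
Assuming only a lower bound for the injectivity radius of $M$, we show that the two volumes differ by $O(\eps)$, which is the optimal order, and that the Laplace spectrum of $M$ tends to that of $N$. Nothing is assumed about the curvature of $M$, and no bound on its volume is given in advance.
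The same method shows that a complete $n$-dimensional manifold containing an isometric copy of a $\delta$-net of $\RR^n$ is Euclidean, unless its volume grows exponentially at a rate of at least $c_n/\delta$.
\end{abstract}

\section{Introduction}

All manifolds in this paper are smooth, connected, without boundary and of dimension $n \geq 2$.
A $\delta$-net in $\RR^n$ is a discrete set whose distance from every point is less than $\delta$.
Eilat and Klartag \cite{EK} proved that a complete surface containing an isometric copy of a planar net is the Euclidean plane, and asked about higher dimensions.
Eilat \cite{E} showed that in any dimension the copy is a net in the ambient manifold $M$, and that all geodesics of $M$ minimize.
Thus $M$ is at finite Gromov--Hausdorff distance from $\RR^n$, and its injectivity radius is infinite.

\medskip
In the plane, the argument ends with an estimate of area and a theorem of Bangert and Emmerich \cite{BE}. In higher dimensions it is not evident that approximate knowledge of distances, together with the injectivity radius, gives any upper bound for the volume. Our main result is that for closed manifolds it determines the volume to first order, and determines the metric tensor in $L^2$.

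\begin{theorem}
Let $N$ be a closed $n$-dimensional Riemannian manifold and let $i_0 > 0$. There exist $\eps_0, C > 0$ such that whenever $M$ is a closed $n$-dimensional Riemannian manifold with $\inj(M) \geq i_0$ and $d_{GH}(M,N) < \eps \leq \eps_0$,
$$ |\vol(M) - \vol(N)| \leq C \eps. $$
Moreover, there are a smooth $C$-Lipschitz surjection $\Phi: M \to N$ that changes distances by at most $C\eps$ and a Borel set $\Gamma \subseteq M$ with
$$ \int_M |\Phi^* g_N - g_M|^2 \leq C\eps, \qquad \vol(M \setminus \Gamma) \leq C \eps, $$
such that $d(x,y) \leq 2 d(\Phi(x), \Phi(y))$ for all $x \in \Gamma$ and $y \in M$.
\label{thm_vol}
\end{theorem}

The theorem applies in particular when a fine net of $N$ embeds isometrically as a fine net of $M$. Rescaling $N$ shows that the order $\eps$ in the volume estimate is optimal. The hypothesis on $\inj(M)$ cannot be dropped, since a tiny ball may be replaced by a region of tiny diameter and huge volume. Write $0 = \lambda_0 < \lambda_1 \leq \ldots$ for the eigenvalues of the Laplacian.

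\begin{theorem}
Let $M_k$ and $N$ be closed $n$-dimensional Riemannian manifolds with $\inf_k \inj(M_k) > 0$ and $d_{GH}(M_k, N) \to 0$. Then $\lambda_j(M_k) \to \lambda_j(N)$ for every $j$.
\label{thm_spec}
\end{theorem}

Conclusions of this kind are usually drawn from curvature bounds. Under a lower Ricci bound, the convergence of volume is Colding's theorem \cite{Co}, and that of the spectrum is due to Cheeger and Colding \cite{CC}; see also Anderson and Cheeger \cite{AC}. Without curvature bounds, Ivanov proved lower semicontinuity of the volume under topological hypotheses \cite{I1}, and stability of the Euclidean boundary distance problem when the volume is {\it assumed} to be almost Euclidean \cite{I2}. The substance of Theorem \ref{thm_vol} is the upper bound for the volume.

\medskip
The estimate behind these theorems is local, and it also applies to the original question.

\begin{theorem}
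For every $n$ there exists $c_n > 0$ with the following property. Let $M$ be a complete $n$-dimensional Riemannian manifold in which a $\delta$-net of $\RR^n$ embeds isometrically. If for some $o \in M$,
$$ \liminf_{r \to \infty} \frac{\log \vol B(o,r)}{r} < \frac{c_n}{\delta}, $$
then $M$ is isometric to $\RR^n$.
\label{thm_net}
\end{theorem}

We were not able to remove the growth hypothesis, so the question of \cite{EK} is not settled here in full. The hypothesis is used once, to absorb a boundary term in Lemma \ref{lem_growth}.

\medskip
Our starting point is the idea of Burago and Ivanov \cite{BI, BI2} to combine distance functions by least squares into a map that does not increase volume; see also \cite{I2}. Integration along geodesics shows that the differential of this map is almost an isometry on most of $M$. Such a map might still cover its image many times, and since the number of sheets is unknown, so is the doubling constant of the volume. Section \ref{sec_reg} shows that there is only one sheet. It replaces balls by connected components of preimages of cubes, as in the theory of Lipschitz light maps \cite{CK}, and uses the uniqueness of geodesics to prevent new sheets from appearing as the scale grows. Allard's strong constancy lemma \cite{Al} keeps the errors from accumulating. Theorems \ref{thm_vol}, \ref{thm_spec} and \ref{thm_net} are proved in Sections \ref{sec_vol}, \ref{sec_spec} and \ref{sec_net}.

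\section{Coordinates with a small defect}
\label{sec_reg}

For $u$ in the unit tangent bundle $SM$ let $\gamma_u$ be the geodesic with $\dot\gamma_u(0) = u$. For a function $h$ on $SM$, we write $\dot h$ for its derivative along the geodesic flow and $\Av h(x)$ for its average over $S_xM$. The Liouville measure $\mu$, defined by $\int h \, d\mu = \int_M \Av h$, is invariant under the flow. The volume of the Euclidean unit ball is $\omega_n$.
By Croke \cite[Theorem 11 and Proposition 14]{Cr}, if $\inj(M) \geq 2s$ then for every $x$ and every smooth domain $\Omega \subseteq B(x,s)$,
\begin{equation}
\text{area}(\partial \Omega) \geq c \vol(\Omega)^{(n-1)/n}
\qquad \text{and} \qquad \vol B(x,s) \geq c s^n,
\label{eq_croke}
\end{equation}
where $c > 0$ depends only on $n$.

\medskip
Set $L = 2\sqrt n$. Let $M$ be complete with $\inj(M) \geq 10$, let $p \in M$ and $B = B(p,3)$. An {\it $\alpha$-chart at $p$} consists of the following data:
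\begin{enumerate}
\item[(i)] A $C^1$ map $f: B \to \RR^n$ with $|df(u)| \leq L$ for all $u \in SB$.
\item[(ii)] Vectors $w_1, \ldots, w_J$ that are $\alpha$-dense in $S^{n-1}$, and $1$-Lipschitz functions $b_1, \ldots, b_J$ on $M$. These functions are $C^1$ on $B$, and for $x \in B$ and $|t| \leq 2$,
$$ |\nabla b_j(x)| = 1, \qquad b_j(\exp_x(t \nabla b_j(x))) = b_j(x) + t. $$
\item[(iii)] A continuous map $v: SB \to \RR^n$ with $|v| \leq L$, which is $C^1$ along geodesics.
\end{enumerate}
We think of $v(u)$ as the direction of $\gamma_u$ on a large scale. The {\it defect} of the chart is
$$ D(u) = |df(u) - v(u)| + \big| |v(u)| - 1 \big| + \max_j |db_j(u) - \langle v(u), w_j \rangle|. $$

\begin{proposition}
There exist $\alpha, r_0 > 0$ depending only on $n$, and for every $\beta > 0$ there exists $\sigma = \sigma(n, \beta) > 0$, with the following property. For any $\alpha$-chart with $|\dot v| \leq \sigma$ there is a Borel set $\Gamma \subseteq B(p,1)$ such that
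\begin{equation}
\vol(B(p,1) \setminus \Gamma) \leq C(n, \beta, J) \int_{SB} (D - \sigma)_+^2 \, d\mu,
\label{eq_bad}
\end{equation}
and $d(y,z) \leq (1+\beta) |f(y) - f(z)|$ for all $y \in \Gamma$ and $z \in B(y, r_0)$.
\label{prop_main}
\end{proposition}

Note that $\vol(B)$ does not enter the statement. Until the end of the section, $c$ and $C$ depend only on $n$. Let $R$ be the smallest power of two with $R \geq 30L$, and put
$$ A = \sqrt n R + 1, \qquad c_0 = \frac{1}{24 A} \leq \frac{1}{10n}. $$
Let $r_0$ be a power of two with $r_0 \leq 1/(10A)$. A constant $\tau = \tau(n) \in (0,c_0)$ will be fixed in Lemma \ref{lem_trap}, and we take $\alpha = \tau$. We may assume that $\beta \leq \tau/64$, and it suffices to prove the proposition with $(1-2\beta)^{-1}$ in place of $1 + \beta$.

\subsection{The good set}

Write $\varphi_j = b_j - \langle f, w_j \rangle$ and $\bar D = \Av D$. Then $|d\varphi_j(u)| \leq D(u)$ and $\big| |df(u)| - 1 \big| \leq D(u)$. By the equivalence of norms on linear and on quadratic forms,
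\begin{equation}
|\nabla \varphi_j| + \Vert df^* df - \text{Id} \Vert \leq C \bar D.
\label{eq_point}
\end{equation}
Extend $(D-\sigma)_+$ by zero outside $SB$, and define
$$ D^*(u) = \sup_{0 < t \leq 1} \frac1t \int_0^t (D - \sigma)_+ (\dot\gamma_u(s)) \, ds, \qquad m = \Av D^*. $$
On $B$ we have $D \leq \sigma + D^*$ and $\bar D \leq \sigma + m$. The Hardy--Littlewood inequality along the flow gives $\int_M m^2 \leq C \int_{SB} (D - \sigma)_+^2 d\mu$.

\medskip
Consider the map
$$ F = \left( f, \frac{2R}{\tau} \varphi_1, \ldots, \frac{2R}{\tau} \varphi_J \right) : B \to \RR^{n+J}. $$
For each $t \in \{0, 1/3, 2/3\}^{n+J}$, the open cubes $2^{-k}((0,1)^{n+J} + z + (-1)^k t)$, where $k \geq 0$ and $z \in \ZZ^{n+J}$, form a dyadic system. For every $k$, each point of $\RR^{n+J}$ lies in the closed middle third of a cube of side $2^{-k}$ from one of these systems. A {\it cell} is a connected component of the preimage under $F$ of one of the cubes. Let $\Gamma$ be the set of $y \in B(p,1)$ such that $m(y) \leq \sigma$ and
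\begin{equation}
\int_U m^2 \leq \sigma^2 \vol(U) \qquad \text{for every cell } U \ni y.
\label{eq_cell}
\end{equation}
Two cells from one system are nested or disjoint. In each system, the maximal cells violating (\ref{eq_cell}) therefore have total volume at most $\sigma^{-2} \int m^2$. This proves (\ref{eq_bad}).

\medskip
Fix $y \in \Gamma$. Subtract constants so that $f$ and all $b_j$ vanish at $y$, translating the cubes accordingly, and write $\psi = \max_j |\varphi_j|$. Since the vectors $w_j$ are $\tau$-dense and the functions $b_j$ are $1$-Lipschitz,
\begin{equation}
d(z,z') \geq (1-\tau) |f(z) - f(z')| - \psi(z) - \psi(z') \qquad (z, z' \in B).
\label{eq_lower}
\end{equation}
We say that the scale $r$ is {\it regular} if $\vol B(y,r) \leq \frac32 \omega_n r^n$ and
\begin{equation}
d(y,z) \leq |f(z)| + \beta r, \qquad \psi(z) \leq \beta r \qquad \text{for all } z \in B(y,r).
\label{eq_reg}
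\end{equation}
We have $\bar D(y) \leq 2\sigma$. Hence by (\ref{eq_point}), if $\sigma$ is small in terms of $n$ and $\beta$, all sufficiently small scales are regular. We shall show that if $r \leq r_0$ is a regular power of two, then $2r$ is regular. The proposition then follows by applying (\ref{eq_reg}) with $r/2 \leq d(y,z) < r$.

\medskip
From now on we assume that such an $r$ is regular, and we rescale the metric, $f$ and the $b_j$ so that $r = 1$. This preserves the defect and does not increase $|\dot v|$. After the rescaling, $B$ contains $B(y,10A)$, the identity in (ii) holds for $|t| \leq 10A$, and $D^*$ controls averages of length up to $10A$.

Choose a cube of side $R$ that has $F(y)$ in its middle third, and let $U$ be the corresponding cell through $y$. Then $|f| < A - 1$ and $\psi < \tau/2$ on $U$. Conversely, $U$ contains every connected set that meets $U$ and on which $|f| < R/3$ and $\psi < \tau/6$.

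\subsection{A regular ball admits no second sheet}

Let $U' \supseteq U$ be the component of $y$ in the set $\{ |f| < A, \ \psi < \tau \}$. The next lemma is where we use the fact that the gradient lines of $b_j$ are minimizing geodesics.

\begin{lemma}
If $\tau$ is small enough in terms of $n$, then $d(y,z) \leq |f(z)| + c_0$ for all $z \in U'$.
\label{lem_trap}
\end{lemma}

\begin{proof}
The constants in this proof are independent of $\tau$. Since $U'$ is connected, it suffices to show that for $z \in U'$ the inequality $d(y,z) \leq |f(z)| + c_0$ implies $d(y,z) \leq |f(z)| + c_0/2$. If $d(y,z) < 1$, this follows from (\ref{eq_reg}). Otherwise $l = |f(z)|$ lies in $[1 - c_0, A]$. Choose $j$ with $|w_j + f(z)/l| \leq \tau$, and consider
$$ \Sigma = \{ x \in \overline B(y, 1/2) \, ; \, b_j(x) = 0 \}. $$
For $x \in \Sigma$ we have $|\langle f(x), w_j \rangle| = |\varphi_j(x)| \leq \tau$, whence $|\langle f(x), f(z) \rangle| \leq C\tau$. By (\ref{eq_lower}) and (\ref{eq_reg}),
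\begin{equation}
d(z,x) \geq \sqrt{l^2 + |f(x)|^2} - C\tau \geq l + \frac{d(y,x)^2}{3A} - C\tau.
\label{eq_parab}
\end{equation}
If $d(y,x) = 1/2$ and $\tau$ is small, the right-hand side exceeds $l + c_0 \geq d(z,y)$. Thus the minimum of $d(z, \cdot)$ on $\Sigma$ is attained at a point $x$ of the open ball. At this point the geodesic to $z$ is tangent to $\pm \nabla b_j$. By (ii),
$$ d(z,x) = |b_j(z) - b_j(x)| = |\langle f(z), w_j \rangle + \varphi_j(z)| \leq l + \tau. $$
Now (\ref{eq_parab}) yields $d(y,x) \leq C\sqrt\tau$. Hence $d(y,z) \leq l + C \sqrt\tau \leq l + c_0/2$.
\end{proof}

In particular $U \subseteq B(y, A)$, and the points of $U'$ with $|f| < 1 - c_0$ lie in $B(y,1)$.

\begin{lemma}
If $\sigma$ is small enough in terms of $n$, then $\vol(U) \leq C$ and $\int_U \bar D \leq C \sigma$.
\label{lem_bounded}
\end{lemma}

\begin{proof}
By (\ref{eq_cell}), the points $z \in U$ with $m(z) \leq 2\sigma$ make up at least $3/4$ of the volume of $U$. Fix such a point, and call $u \in S_zM$ {\it straight} if $D^*(u) \leq \sqrt\sigma$. The other directions have probability at most $2\sqrt\sigma$. As $|\dot v| \leq \sigma$, for a straight $u$ and $0 \leq t \leq A$,
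$$ |f(\gamma_u(t)) - f(z) - t \, df(u)| + |\psi(\gamma_u(t)) - \psi(z)| \leq C \sqrt\sigma. $$
The differential of $f$ at $z$ is within $C\sigma$ of an isometry, and $|f(z)| < A - 1$. Therefore the pairs $(u,t) \in S_zM \times [0,A]$ with $u$ straight and $|f(z) + t \, df(u)| \leq 1/2$ form a set of measure at least $c$. For such a pair, the segment $\gamma_u([0,t])$ stays in $U'$, and Lemma \ref{lem_trap} places its endpoint in $B(y,1)$. By the invariance of $\mu$,
$$ c \vol(U) \leq \int_0^A \mu \{ u \, ; \, \gamma_u(t) \in B(y,1) \} \, dt = A \vol B(y,1) \leq C. $$
Finally, $\int_U \bar D \leq \int_U (\sigma + m) \leq 2\sigma \vol(U)$ by (\ref{eq_cell}).
\end{proof}

\subsection{Passing to the next scale}

We need a version of Allard's strong constancy lemma \cite{Al}. For completeness we include the argument of De Philippis and Rindler \cite{DR}.

\begin{lemma}
Let $\theta_k$ be non-negative measures of bounded mass on an open set $O \subseteq \RR^n$. Suppose that $\nabla \theta_k = \dv E_k + \nu_k$, where $E_k$ and $\nu_k$ are measures with $|E_k|(O) \to 0$ and $\sup_k |\nu_k|(O) < \infty$. Then a subsequence of $\theta_k$ converges, in total variation on compact sets, to a locally integrable function.
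\label{lem_allard}
\end{lemma}

\begin{proof}
Multiplying by a cutoff, we may assume that the measures are defined on $\RR^n$ and supported in a fixed ball. Then $\theta_k = K * \nu_k + T E_k$, where $K$ is the gradient of the Newton kernel and $T = \Delta^{-1} \dv \dv$ is of weak type $(1,1)$. Along a subsequence, $K * \nu_k \to \theta$ in $L^1_{loc}$. Mollify the $k$-th measures at a scale $s_k \to 0$; this preserves the last convergence. Then $TE_k \to 0$ both in measure and as distributions. The negative part of $TE_k$ is at most $|K * \nu_k|$, which is locally uniformly integrable, so it tends to zero in $L^1_{loc}$. By the convergence as distributions, so does the positive part. Since the $s_k$ may be arbitrarily small and total variation is lower semicontinuous, the lemma follows.
\end{proof}

\begin{lemma}
If $\sigma$ is small enough in terms of $n$ and $\beta$, then the scale $2$ is regular.
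\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\sigma \to 0$. We suppress its index and pass freely to subsequences. Let $O \subseteq \RR^n$ be the open ball of radius $R/3$ about the origin. By (\ref{eq_point}) and Lemma \ref{lem_bounded} we have $\int_U |\nabla \psi| \leq C\sigma$. The coarea formula provides $t \in (\tau/16, \tau/8)$ such that $\{\psi < t\}$ has perimeter at most $C\sigma$ in $U$. Set
$$ \Omega = \{ x \in U \, ; \, f(x) \in O, \ \psi(x) < t \}. $$
For $\zeta \in C_c^\infty(O)$, the function $1_\Omega \cdot \zeta \circ f$ has compact support in $U$.

The vector fields $Y_i = n \Av (v_i(u) u)$ satisfy $|Y_i - \nabla f_i| \leq n \bar D$. By the invariance of $\mu$, they also satisfy $|\dv Y_i| = n |\Av \dot v_i| \leq n \sigma$ in the sense of distributions. Let $g$ be one of the three functions $1$, $\psi$ and $d(y, \cdot)$, and let $\theta^g$ be the image under $f$ of the measure $g \, 1_\Omega \, d\vol$. Pairing $Y_i$ with the derivative of $g \, 1_\Omega \cdot \zeta \circ f$ gives
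$$ \left| \int_\Omega g \sum_l \partial_l \zeta(f) \langle \nabla f_l, Y_i \rangle + \int_\Omega \zeta(f) \langle \nabla g, Y_i \rangle \right| \leq C \sigma \sup |\zeta|. $$
Since $\langle \nabla f_l, Y_i \rangle = \delta_{li} + O(\bar D)$, this means that on $O$,
\begin{equation}
\nabla \theta^g = \dv E + \nu, \qquad |E|(O) \leq C\sigma, \qquad |\nu| \leq f_*(|\nabla g| \, 1_\Omega \, d\vol) + \nu',
\label{eq_const}
\end{equation}
where $\nu'$ is a non-negative measure of mass at most $C\sigma$. Thus Lemma \ref{lem_allard} applies.

\medskip
For $g = 1$, the limit is a constant $\theta$. Let $\Omega^* = \Omega \cap \{ \bar D \leq \sqrt\sigma \}$. Then $\vol(\Omega \setminus \Omega^*) \to 0$, and the Jacobian of $f$ is $1 + o(1)$ on $\Omega^*$. By the area formula, the integer-valued function $\xi \mapsto \#(\Omega^* \cap f^{-1}(\xi))$ tends to $\theta$ in $L^1_{loc}(O)$. Hence $\theta$ is an integer. It is positive by (\ref{eq_croke}), because $B(y,1) \subseteq \Omega$. By Lemma \ref{lem_trap},
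$$ \theta \, \omega_n (1 - c_0)^n \leq \limsup \vol B(y,1) \leq \tfrac32 \omega_n, $$
so $\theta < 2$. We conclude that $\theta = 1$.

Let $K \subseteq O$ be the closed ball of radius $5L$ about the origin. We have shown that, after discarding a set of volume $o(1)$ from $\Omega \cap f^{-1}(K)$, the map $f$ is injective with Jacobian $1 + o(1)$. For the other two choices of $g$, the limit $G$ of $\theta^g$ therefore satisfies
\begin{equation}
\int_{\Omega \cap f^{-1}(K)} |g - G \circ f| \longrightarrow 0.
\label{eq_L1}
\end{equation}
By (\ref{eq_const}), the function $G$ is constant for $g = \psi$, and $1$-Lipschitz for $g = d(y, \cdot)$.

\medskip
Let $Z = \{ z \in B(y,3) \cap U \, ; \, \psi(z) \leq \tau/32 \}$. For $z \in Z$ and $s \leq \tau / (64(1+L))$, the ball $B(z,s)$ lies in $\Omega \cap f^{-1}(K)$. Averaging over this ball and using (\ref{eq_croke}) and (\ref{eq_L1}), we get $|g(z) - G(f(z))| \leq Cs + o(1) s^{-n}$. Hence $g - G \circ f \to 0$ uniformly on $Z$. Taking $z = y$ shows that $G(0) = 0$. It follows that uniformly for $z \in Z$,
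$$ \psi(z) = o(1) \qquad \text{and} \qquad d(y,z) \leq |f(z)| + o(1). $$
In particular $Z$ is eventually both open and closed in $B(y,3)$, so that $Z = B(y,3)$. This proves (\ref{eq_reg}) for $r = 2$. Finally $B(y,2) \subseteq \Omega$, and by (\ref{eq_lower}) we have $|f| \leq 2/(1-\tau) + o(1)$ on this ball. As $\theta = 1$,
$$ \vol B(y,2) \leq (1-\tau)^{-n} \omega_n 2^n + o(1) < \tfrac32 \omega_n 2^n. $$
The scale $2$ is thus eventually regular, a contradiction.
\end{proof}

This completes the proof of Proposition \ref{prop_main}.

\section{The volume of a closed manifold}
\label{sec_vol}

We now work under the assumptions of Theorem \ref{thm_vol}. Constants depend on $N$ and $i_0$, and $\eps$ is small in terms of them. Fix $\rho = \min \{ i_0, \inj(N) \} / 10$, and write $d_q = d(q, \cdot)$ for $q \in N$. A correspondence between $M$ and $N$ of distortion at most $2\eps$ provides maps $\pi: M \to N$ and $N \ni q \mapsto \tilde q \in M$ that change distances by at most $2\eps$, and such that
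$$ b_q := d(\tilde q, \cdot) \qquad \text{satisfies} \qquad |b_q - d_q \circ \pi| \leq 2\eps. $$

There are a finite set $Q \subseteq N$ and smooth functions $a_q \geq 0$ for $q \in Q$, supported in $\{ \rho < d_q < 3\rho \}$, such that
\begin{equation}
\sum_q a_q \, \nabla d_q \otimes \nabla d_q = \text{Id},
\label{eq_john}
\end{equation}
and such that at every $y \in N$ the vectors $\nabla d_q(y)$ with $a_q(y) \geq c$ are $\alpha$-dense in $S_yN$.
Indeed, at a given point take an $\alpha/2$-dense finite union of orthonormal bases whose tensor squares span the symmetric tensors, and take the points $q$ at distance $2\rho$ in these directions. Then (\ref{eq_john}) has a positive solution at the given point, and hence a smooth positive solution nearby. Combine these solutions by a partition of unity.

\medskip
Define $\Phi(x)$ to be the solution $y$, close to $\pi(x)$, of the equation
$$ \sum_q a_q(y) \big( b_q(x) - d_q(y) \big) \nabla d_q(y) = 0. $$
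If $b_q(x)$ is replaced by $d_q(y_0)$, then $y_0$ is a solution, at which the derivative in $y$ equals $-\text{Id}$. By the implicit function theorem and the compactness of $N$, the solution is therefore unique in a ball of fixed radius about $\pi(x)$, and $d(\Phi(x), \pi(x)) \leq C\eps$. The map $\Phi$ is smooth, because each $b_q$ is smooth wherever it enters the equation. It changes distances by at most $C\eps$. Differentiating, we find that for $u \in SM$,
$$ d\Phi(u) = \sum_q a_q \, db_q(u) \nabla d_q + O(\eps), $$
where $a_q$ and $\nabla d_q$ are evaluated at $\Phi(x)$. Set $e_q(u) = db_q(u) - \langle \nabla d_q, d\Phi(u) \rangle$. Expand the squares, and use (\ref{eq_john}) together with $\sum_q a_q = n$ and $\Av (db_q)^2 = 1/n$. We obtain
\begin{equation}
0 \leq \Av \sum_q a_q e_q^2 = 1 - \Av |d\Phi(u)|^2 + O(\eps).
\label{eq_trace}
\end{equation}
Thus the squared Hilbert--Schmidt norm of $d\Phi$ is at most $n + C\eps$, and $\Jac \Phi \leq 1 + C\eps$.

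\medskip
For $u \in S_xM$, let $V(u)$ be the unit vector at $\Phi(x)$ pointing towards $\Phi(\gamma_u(\rho))$. Since $\Phi$ is Lipschitz, the covariant derivative of $V$ along the flow is bounded by $C$.

\begin{lemma}
We have $\int_{SM} (1 - |d\Phi(u)|^2) \, d\mu \leq C \eps \vol(M)$ and
$$ \int_{SM} \Big( |d\Phi(u) - V(u)|^2 + \sum_q a_q e_q^2 \Big) d\mu \leq C \eps \vol(M). $$
\label{lem_defect}
\end{lemma}

\begin{proof}
Fix $u$ and write $\eta = \Phi \circ \gamma_u$. For $0 \leq t \leq \rho/2$, let $V_t$ be the unit vector at $\eta(t)$ pointing towards $\eta(\rho)$. The function
$$ y \mapsto d(y, \eta(\rho)) + d(\eta(\rho), \eta(\rho + t)) - d(y, \eta(\rho + t)) $$
is non-negative, is at most $C\eps$ at $\eta(t)$, and has bounded Hessian in a ball of fixed radius about $\eta(t)$. Its gradient at $\eta(t)$ is thus $O(\sqrt\eps)$, that is, $|V_t - V(\dot\gamma_u(t))| \leq C\sqrt\eps$. Moreover,
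$$ \int_0^{\rho/2} \langle \dot\eta, V_t \rangle \, dt = d(\eta(0), \eta(\rho)) - d(\eta(\rho/2), \eta(\rho)) \geq \rho/2 - C\eps. $$
Consequently,
$$ \frac12 \int_0^{\rho/2} |\dot\eta - V(\dot\gamma_u(t))|^2 dt \leq \int_0^{\rho/2} |\dot\eta - V_t|^2 dt + C\eps \leq \int_0^{\rho/2} (|\dot\eta|^2 - 1) \, dt + C\eps. $$
Integrate over $u$, use the invariance of $\mu$, and combine the result with (\ref{eq_trace}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_vol}]
Let $s > 0$ be small and $p \in M$, and use normal coordinates in $N$ about $\Phi(p)$. Divide all distances by $s$. We obtain an $\alpha$-chart at $p$ in which $f$ and $v$ are the coordinate expressions of $\Phi$ and $V$. Its functions are the $b_q/s$ with $a_q(\Phi(p)) \geq c$, and the corresponding vectors are $\nabla d_q(\Phi(p))$. For this chart $|\dot v| \leq Cs$ and
$$ D \leq Cs + C |d\Phi(u) - V(u)| + C \Big( \sum_q a_q e_q^2 \Big)^{1/2}. $$
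Take $\beta = 1/2$, and fix $s$ so small that $Cs \leq \sigma$. The manifold $M$ is covered by a bounded number of balls $B(p,s)$. Remove from $M$ the exceptional sets given by Proposition \ref{prop_main} in these balls, and call the remaining set $\Gamma$. By Lemma \ref{lem_defect},
\begin{equation}
\vol(M \setminus \Gamma) \leq C \eps \vol(M).
\label{eq_gamma}
\end{equation}
For $x \in \Gamma$ we have $d(x,y) \leq 2 d(\Phi(x), \Phi(y))$. This follows from the proposition when $d(x,y) < r_0 s$, and otherwise from the fact that $\Phi$ changes distances by at most $C\eps$. In particular $\Phi$ is injective on $\Gamma$.

The tensor $\mathfrak h = \Phi^* g_N - g_M$ is bounded, and satisfies
$$ |\mathfrak h|^2 \leq C \Av |d\Phi(u) - V(u)|^2, \qquad \tr \mathfrak h = n (\Av |d\Phi(u)|^2 - 1). $$
Since $\Jac \Phi \geq 1 + \frac12 \tr \mathfrak h - C |\mathfrak h|^2$ and $\Jac \Phi \leq 1 + C\eps$, Lemma \ref{lem_defect} gives
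\begin{equation}
\int_M \left( |\mathfrak h|^2 + |\Jac \Phi - 1| \right) \leq C \eps \vol(M).
\label{eq_jac}
\end{equation}
Hence $\vol(N) \geq \int_\Gamma \Jac \Phi \geq (1 - C\eps) \vol(M)$. In particular $\vol(M) \leq 2\vol(N)$, so the right-hand sides of (\ref{eq_gamma}) and (\ref{eq_jac}) are $O(\eps)$.

It remains to show that $\Phi$ is onto, for then $\vol(N) \leq \int_M \Jac \Phi \leq (1 + C\eps) \vol(M)$. Triangulate $N$ by simplices of diameter at most $\eps$, and order the vertices. Send each vertex $q$ to $\tilde q$, and extend over the simplices by iterated geodesic cones, as in \cite[Section 2]{E}. Since $\inj(M) \geq i_0$, this defines a continuous map $\Psi: N \to M$, under which every simplex has an image of diameter at most $C\eps$. Thus $\Phi \circ \Psi$ is within $C\eps$ of the identity. It is therefore homotopic to the identity, and is onto.
\end{proof}

\section{The spectrum}
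\label{sec_spec}

Let us prove Theorem \ref{thm_spec}. Apply Theorem \ref{thm_vol} to $M = M_k$, omitting the index from $\Phi$, $\Gamma$ and $\mathfrak h$. By (\ref{eq_gamma}), (\ref{eq_jac}) and the surjectivity of $\Phi$, the image under $\Phi$ of the volume measure tends to that of $N$ in total variation. Also $\mathfrak h$ is bounded and tends to zero in $L^2$. Hence for a smooth function $G$ on $N$, the $L^2$ norms of $G \circ \Phi$ and of its gradient tend to those of $G$. The min-max principle yields $\limsup \lambda_j(M_k) \leq \lambda_j(N)$.

\medskip
For the opposite inequality, let $g_k$ be smooth functions on $M_k$, bounded in $W^{1,2}$. Pull back by $\Phi$ a fixed fine partition of unity on $N$. The isoperimetric inequality in (\ref{eq_croke}), applied to the pieces of $g_k^2$, shows that $g_k$ is bounded in $L^{2n/(n-1)}$. Define $G_k = g_k \circ (\Phi|_\Gamma)^{-1}$ on $\Phi(\Gamma)$, and $G_k = 0$ elsewhere. This sequence is bounded in $L^{2n/(n-1)}(N)$, and by H\"older's inequality $\int G_k^2 - \int g_k^2 \to 0$. We claim that a subsequence of $G_k$ converges in $L^2$ to a function $G$ with
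\begin{equation}
\int_N |\nabla G|^2 \leq \liminf \int_{M_k} |\nabla g_k|^2.
\label{eq_lsc}
\end{equation}

Let $O \subseteq N$ be a small ball. Its preimage lies in a geodesic ball of radius less than $\inj(M_k)$, so it is orientable, and $\Phi: \Phi^{-1}(O) \to O$ is proper. Each point of $\Phi(\Gamma)$ has a single preimage in $M_k$. Thus for large $k$ we may choose the orientations so that the degree is $1$, and then $\det d\Phi > 0$ over every regular value in $\Phi(\Gamma) \cap O$. The function
$$ H_k(y) = \sum_{x \in \Phi^{-1}(y)} \text{sign}(\det d_x\Phi) \, g_k(x) $$
therefore satisfies $\int_O |H_k - G_k| \leq C \int_{M_k \setminus \Gamma} |g_k| \to 0$. For a smooth vector field $Y$ with compact support in $O$, the Stokes theorem gives
$$ \left| \int_O H_k \dv Y \right| = \left| \int dg_k \wedge \Phi^*(\iota_Y \vol_N) \right| \leq \int_{\Phi^{-1}(O)} |\nabla g_k| \, (1 + C|\mathfrak h|) \, |Y \circ \Phi|. $$
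Hence $H_k$ is bounded in $BV(O)$. Covering $N$ by finitely many balls, we find a subsequence of $G_k$ that converges in $L^1(N)$, and so in $L^2(N)$. The last inequality shows that the limit satisfies $\int_O |\nabla G|^2 \leq \liminf \int_{\Phi^{-1}(O)} |\nabla g_k|^2$ for every small ball $O$. Summing over disjoint balls that cover almost all of $N$ proves (\ref{eq_lsc}).

Pass to a subsequence realizing $\liminf \lambda_j(M_k)$, and apply the claim to the first $j+1$ orthonormal eigenfunctions of $M_k$ and to their linear combinations. The limits span a $(j+1)$-dimensional space on which the Rayleigh quotient is at most $\liminf \lambda_j(M_k)$. This proves Theorem \ref{thm_spec}.

\section{Euclidean nets}
\label{sec_net}

We turn to Theorem \ref{thm_net}. Rescale so that $\delta = 1$, and regard the net $X$ as a subset of both $\RR^n$ and $M$. The growth hypothesis does not depend on $o$, so we may assume that $o = 0 \in X$. Constants again depend only on $n$. We use the following results of Eilat \cite[Theorems 1.3 and 1.4, Section 3, Corollary 6.1]{E}.
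\begin{enumerate}
\item[(a)] All geodesics of $M$ minimize, and every point of $M$ is within $2n$ of $X$.
\item[(b)] For $w \in S^{n-1}$ there is a unique $1$-Lipschitz function $B_w$ on $M$ with $B_w(p) = \langle p, w \rangle$ for $p \in X$. In particular $B_{-w} = -B_w$. Every point lies on a complete geodesic along which $B_w$ grows with unit speed.
\item[(c)] The maps $B_w(x)$ and $\nabla B_w(x)$ are continuous in $(x,w)$, and $w \mapsto \nabla B_w(x)$ is a homeomorphism onto $S_xM$ for each $x$.
\end{enumerate}
For $u \in S_xM$ define $v(u) \in S^{n-1}$ by $u = \nabla B_{v(u)}(x)$. Then $v$ is continuous and $\dot v = 0$. Fix an $\alpha$-dense family $W$ made of $k = k(n)$ orthonormal bases of $\RR^n$, and set
$$ f = \frac1k \sum_{w \in W} B_w \, w, \qquad e(x) = \sup_{w \in S^{n-1}} |B_w(x) - \langle f(x), w \rangle|. $$
The map $f$ is $\sqrt n$-Lipschitz and is the identity on $X$. By (a) we have $e \leq C$, and $f$ changes distances by at most $C$.

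\subsection{The volume of large balls}

Consider the functions
$$ \mathcal E = \Av \frac1k \sum_{w \in W} \big( dB_w(u) - \langle v(u), w \rangle \big)^2, \qquad h(u) = B_{v(u)}(x) - \langle f(x), v(u) \rangle. $$
We have $\dot h = 1 - \langle df(u), v(u) \rangle$, and expanding the squares gives $\mathcal E = 2 \Av \dot h$. As $|h| \leq e$, every compactly supported Lipschitz function $\chi$ satisfies
\begin{equation}
\int_M \chi \, \mathcal E \leq 2 \int_M e \, |\nabla \chi|.
\label{eq_flux}
\end{equation}
At each point and each scale, $f$, $v$ and $(B_w)_{w \in W}$ form an $\alpha$-chart with $\Av D^2 \leq C \mathcal E$. In particular $\Vert df^* df - \text{Id} \Vert^2 \leq C \mathcal E$. Replacing $v(u)$ by $df(u)$ in the definition of $\mathcal E$ minimizes the sum, and its average becomes $1 - \tr(df^*df)/n$. Hence $\tr(df^* df) \geq n - n\mathcal E$, and $\Jac f \geq 1 - C \mathcal E$.

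\medskip
Let $\beta > 0$, and let $s$ be larger than a constant depending on $n$. The balls of radius $s$ about a maximal $s$-separated set cover $M$. The concentric balls of radius $3s$ have bounded overlap, since $f$ changes distances by at most $C$. Applying Proposition \ref{prop_main} at scale $s$ in each of them, we get a set $\Gamma_{\beta,s} \subseteq M$ such that
\begin{equation}
\vol(B(o,r) \setminus \Gamma_{\beta,s}) \leq C(n,\beta) \int_{B(o, r + 4s)} \mathcal E \qquad \text{for all } r > 0,
\label{eq_bad2}
\end{equation}
and $d(y,z) \leq (1+\beta)|f(y) - f(z)|$ whenever $y \in \Gamma_{\beta,s}$ and $d(y,z) < r_0 s$.
The fibers of $f$ have diameter at most $C$. Thus $f$ is injective on $\Gamma = \Gamma_{1,s}$ for a suitable $s = s(n)$. By the area formula, for every Borel function $H \geq 0$ on $\RR^n$,
\begin{equation}
\int_M H \circ f \leq \int_{\RR^n} H + \int_M (1_{M \setminus \Gamma} + C \mathcal E) \, H \circ f.
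\label{eq_area}
\end{equation}
Write $\mathcal V(r) = \vol B(o,r)$.

\begin{lemma}
If $c_n$ is small enough, then $\mathcal V(r) \leq C(1+r)^n$, and as $r \to \infty$,
$$ \int_{B(o,r)} e = o(r^n), \qquad \int_{B(o,r)} (1_{M \setminus \Gamma} + \mathcal E) = o(r^{n-1}). $$
\label{lem_growth}
\end{lemma}

\begin{proof}
Use (\ref{eq_area}) with the indicator of a ball, then (\ref{eq_bad2}), and then (\ref{eq_flux}) with a cutoff of slope $1/T$. This gives
$$ \mathcal V(r) \leq \omega_n (r + C)^n + \frac{C}{T} \, \mathcal V(r + C + T) \qquad (r, T > 0). $$
Hence there is $T_1 = T_1(n)$ with $\mathcal V(r) \leq \omega_n (r + C)^n + \mathcal V(r + T_1)/4$. By iteration,
$$ \mathcal V(r) \leq C(1+r)^n + 4^{-j} \, \mathcal V(r + jT_1) \qquad (j \geq 1). $$
Take $c_n = 1/T_1$. The hypothesis of the theorem implies that the last term tends to zero along a sequence of $j$. This proves the first assertion. It now follows from (\ref{eq_flux}) that $\int_{B(o,r)} \mathcal E \leq C r^{n-1}$ for $r \geq 1$.

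Next fix a large $T$, and choose $\beta = T^{-2}$ and $s > 2T/r_0$. Given $y \in \Gamma_{\beta,s}$ and $w \in S^{n-1}$, pick $p \in X$ with $|p - f(y) - Tw| < 1$. Then $d(y,p) < 2T$, and therefore
$$ B_w(y) \geq \langle p, w \rangle - d(y,p) \geq \langle p, w \rangle - (1+\beta)|p - f(y)| \geq \langle f(y), w \rangle - C/T. $$
The same holds for $-w$, so $e \leq C/T$ on $\Gamma_{\beta,s}$. By (\ref{eq_bad2}), the complement of this set has volume $O(r^{n-1})$ in $B(o,r)$. Since $T$ is arbitrary, $\int_{B(o,r)} e = o(r^n)$. The last assertion follows by applying (\ref{eq_flux}) and (\ref{eq_bad2}) once more.
\end{proof}

For $a > 0$ define
$$ \varrho(x) = \sqrt{a^2 + d(o,x)^2}, \qquad I(a) = \int_M \varrho^{-n-1}. $$
In $\RR^n$ this integral equals $\kappa / a$ for a constant $\kappa = \kappa(n)$. Since $B_w(o) = 0$, we have $d(o, \cdot) \geq |f| - e$. Thus for $a \geq 1$,
$$ \varrho^{-n-1} \leq (a^2 + |f|^2)^{-(n+1)/2} + C e \, \varrho^{-n-2}, $$
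and the first term on the right is at most $C \varrho^{-n-1}$. Apply (\ref{eq_area}), and estimate the error terms by Lemma \ref{lem_growth} and integration by parts in the radius. We obtain
\begin{equation}
I(a) \leq \frac{\kappa}{a} + o(a^{-2}) \qquad \text{as } a \to \infty.
\label{eq_asymp}
\end{equation}

\subsection{A differential inequality}

It remains to show that (\ref{eq_asymp}) forces $M$ to be flat. We combine the Berger--Kazdan inequality with Santal\'o's formula, as Croke does in \cite{Cr}, and compare the resulting differential inequality with the Euclidean one, as Ledoux does in \cite{Le}. For related sharp lower bounds on the volume of balls, see \cite{BV}.

The Berger--Kazdan inequality \cite[Appendices D and E]{Be} reads as follows. Let $\mathcal R(t)$ be a continuous family of symmetric $(n-1) \times (n-1)$ matrices on $[0,l]$ such that $Y'' + \mathcal R Y = 0$ has no conjugate points in $(0,l)$. Let $Y(s, \cdot)$ be the matrix solution with $Y(s,s) = 0$ and $\partial_t Y(s,s) = \text{Id}$. Then
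\begin{equation}
\int_0^l \int_s^l \det Y(s,t) \, dt \, ds \geq c_1 l^{n+1},
\label{eq_BK}
\end{equation}
where $c_1$ is the constant for which equality holds when $\mathcal R = (\pi/l)^2 \, \text{Id}$.

\medskip
Let $\Lambda$ be the even function on $(-1,1)$ with $\Lambda(0) = 1$ and $\Lambda''(p) = -n(1-p^2)^{-n/2-1}$. It is strictly concave, and $\Lambda(p) - p\Lambda'(p) = (1-p^2)^{-n/2}$.

\begin{lemma}
Let $\varrho: \RR \to (0,\infty)$ be smooth, with $|\varrho'| < 1$ and $S = \int \varrho^{-2} < \infty$, and suppose that $\varrho(t) \to \infty$ as $|t| \to \infty$. Then
$$ \int_\RR \varrho^{-n-2} \Lambda(\varrho') \, dt \leq \frac{S^{n+1}}{(n+1)\pi^n}, $$
with equality if and only if $\varrho(t)^2 = b^2 + (t - t_0)^2$ for some $b > 0$ and $t_0 \in \RR$.
\label{lem_1d}
\end{lemma}

\begin{proof}
Set $b = \min \varrho$ and $p(\varrho) = \sqrt{1 - b^2/\varrho^2}$. By concavity,
$$ \Lambda(\varrho') \leq \Lambda(p) + \Lambda'(p)(|\varrho'| - p) = (\varrho/b)^n - |\Lambda'(p)| \, |\varrho'|. $$
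The function $\varrho$ takes every value larger than $b$ at least twice. Integrating by parts,
$$ 2 \int_b^\infty \varrho^{-n-2} |\Lambda'(p(\varrho))| \, d\varrho = \frac{2n \, b^{-n-1}}{n+1} \int_0^1 \frac{dp}{\sqrt{1-p^2}} = \frac{n\pi}{n+1} b^{-n-1}. $$
The integral in the lemma is thus at most $b^{-n} S - n\pi b^{-n-1}/(n+1)$. This expression is maximal at $b = \pi/S$, where it takes the stated value. Equality forces $|\varrho'| = p(\varrho)$ everywhere, and the smooth solutions tending to infinity at both ends are those listed. For these, every step is an equality.
\end{proof}

\begin{lemma}
For all $a > 0$ we have $I(a)^2 \geq -\kappa I'(a)$. If equality holds for some $a$, then $M$ is isometric to $\RR^n$.
\label{lem_ode}
\end{lemma}

\begin{proof}
Since all geodesics minimize, the geodesic flow is free and proper. We may write $d\mu = d\gamma \, dt$, where $d\gamma$ is a measure on the space of oriented geodesics. Polar coordinates give
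$$ I(a)^2 = n\omega_n \int d\gamma \iint_{s < t} \varrho(s)^{-n-1} \varrho(t)^{-n-1} \det Y(s,t) \, ds \, dt, $$
where $Y$ solves the Jacobi equation along $\gamma$, and $\varrho(t)$ stands for $\varrho(\gamma(t))$. In the variable $\int \varrho^{-2} dt$, the matrices $Y(s,t)/(\varrho(s)\varrho(t))$ form the normalized solution of the Jacobi equation with coefficient $\varrho^4 \mathcal R + \varrho^3 \varrho'' \, \text{Id}$. Applying (\ref{eq_BK}) on an exhausting sequence of intervals, we see that the inner double integral is at least $c_1 (\int \varrho^{-2} dt)^{n+1}$. By Lemma \ref{lem_1d},
$$ I(a)^2 \geq c_2 \int_M \varrho^{-n-2} \Av \Lambda(d\varrho(u)), $$
where $c_2 = c_2(n)$. The use of Fubini's theorem is justified because $\Lambda \leq 1$ and $\varrho^{-n-2}$ is integrable.

Let $\bar\Lambda(q)$ be the average of $\Lambda(q u_1)$ over $u \in S^{n-1}$. The formula for the volume of an ellipsoid shows that $\bar\Lambda - q \bar\Lambda' = (1 - q^2)^{-1/2}$. As $\bar\Lambda$ is smooth and even, $\bar\Lambda(q) = \sqrt{1-q^2}$. Since $1 - |\nabla \varrho|^2 = a^2/\varrho^2$, we obtain
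$$ I(a)^2 \geq c_2 \, a \int_M \varrho^{-n-3} = -\frac{c_2}{n+1} I'(a). $$
In $\RR^n$ we have $\varrho(t)^2 = b^2 + (t-t_0)^2$ on each line. The transformed coefficient is then $b^2 \, \text{Id}$ on an interval of length $\pi/b$, and every step above is an equality. Hence $c_2/(n+1) = \kappa$.

Suppose that equality holds in $M$. By Lemma \ref{lem_1d}, the smooth function $d(o,\cdot)^2$ has second derivative $2$ along almost every geodesic. Its Hessian is therefore $2g_M$. In polar coordinates $g_M = dr^2 + g_r$ about $o$, this says that $\partial_r g_r = 2g_r/r$. Thus $g_r$ is $r^2$ times the round metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_net}]
By Lemma \ref{lem_ode}, the function $a - \kappa/I(a)$ is non-decreasing. It tends to zero as $a \to 0$, since $I(a) \to \infty$. By (\ref{eq_asymp}), its limit at infinity is at most zero. Hence it vanishes identically, and equality holds in Lemma \ref{lem_ode}. Therefore $M$ is isometric to $\RR^n$.
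\end{proof}

\end{document}
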